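\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RW}{RW}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
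\newcommand{\cW}{\mathcal{W}}

\title{Symplectic varieties with no deformation quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth quasi-projective symplectic variety which admits no deformation quantization, either algebraic or holomorphic. Fedosov's existence theorem therefore does not extend to the Lie pairs associated with complex manifolds. The example comes from a realization theorem: every nonzero cohomology class of the group of formal symplectomorphisms is nonzero on some algebraic family of pointed symplectic varieties. The same theorem shows that the Rozansky--Witten classes of quasi-projective symplectic varieties detect every nonzero linear combination of Jacobi diagrams.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Every real symplectic manifold admits a deformation quantization \cite{DL,Fe}. Sti\'enon and Xu \cite{SX} extended the resolution on which Fedosov's proof rests from manifolds to Lie pairs, with a view to quantizing other geometric objects. One of their main examples is a complex manifold $X$, regarded as the Lie pair $(T_X\otimes\CC,T_X^{0,1})$. Their Fedosov dg manifold always exists, and it leads to a formality theorem \cite{LSX}. It does not tell us whether the existence theorem itself survives. Can the sheaf of functions on a complex symplectic manifold, or on a smooth symplectic variety, always be quantized?

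Two partial answers have been known for over twenty years. Nest--Tsygan \cite{NT}, in the holomorphic setting, and Bezrukavnikov--Kaledin \cite{BK}, in the algebraic one, proved that a quantization exists if
\[ H^i(X,\CC)\to H^i(X,\cO_X) \]
is onto for $i=1,2$. This covers affine varieties and projective varieties. Without any hypothesis, one can still quantize $X$ by an algebroid stack \cite{Kas,Ko01,PS}, but such a stack need not come from a sheaf of algebras. Obstruction classes are known for this problem and for related ones \cite{NT,BK,Bo}, and Willwacher \cite{Wi} found a module over a Poisson algebra which cannot be quantized. To our knowledge, however, no symplectic variety or complex symplectic manifold without a quantization was known.

We prove that such varieties exist. Theorem~\ref{thm:noquant} provides a smooth quasi-projective symplectic variety $X$ such that neither $X$ nor the K\"ahler manifold $X^{\an}$ admits a quantization.

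The first obstruction involves the Rozansky--Witten class $\Theta\in H^2(X,\cO_X)$ of the theta graph. It is not enough that $\Theta$ be nonzero: it is nonzero for a K3 surface, which can be quantized. The class $\Theta$ can be cancelled by a de Rham class, and also by the square of a first-order correction to the quantization. Both possibilities are easy to exclude on the classifying stack of the group of formal symplectomorphisms. The difficulty is that this group is infinite-dimensional, and that its finite-dimensional quotients do not act on a symplectic variety in the required way.

We overcome this difficulty with a realization theorem, Theorem~\ref{thm:real}. For any $m$, it provides an algebraic family of pointed symplectic varieties on which all cohomology classes of weight less than $m$ of that group are independent. The proof has three steps. We start from a torsor under a finite-dimensional quotient of the group, on a projective variety obtained from Totaro's approximation of a classifying space \cite{To}. The obstructions to lifting it to the whole group have weight at least $m$. Next we pass to a cyclic cover of degree $m$ and rescale the torsor by the equation of the ramification divisor. This kills all of these obstructions at once and preserves the cohomology of lower weight. Finally, the rescaling has made the normal bundle of the resulting formal family negative, so that Artin's theorems \cite{Ar69,Ar70} make the family algebraic. Cyclic covers are a standard tool in vanishing theorems \cite{EV}; the second step uses them to truncate a deformation problem.

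The realization theorem has a second consequence. Rozansky and Witten \cite{RW} attached weight systems to hyperk\"ahler manifolds. Kontsevich \cite{Ko99} and Kapranov \cite{Ka} showed that they only depend on the formal geometry of the holomorphic symplectic structure; see also \cite{RoW}. For a symplectic variety $X$, one obtains a linear map
\[ \RW_X:\mathcal{B}_{k,\ell}\to H^k(X,\Omega^\ell_X) \]
on the space of Jacobi diagrams with $k$ trivalent and $\ell$ univalent vertices. We prove in Theorem~\ref{thm:RW} that $\RW_X$ is injective for a suitable quasi-projective $X$. Every weight system therefore arises from a symplectic variety. By a theorem of Vogel \cite{Vo}, the analogous statement for semisimple Lie superalgebras is false.

Our varieties are noncompact and have large dimension. We do not treat real foliations, and we make no claim about the weight systems of compact hyperk\"ahler manifolds.

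\section*{Terminology and notations}

\subsubsection*{Varieties}
Varieties are complex and irreducible. A symplectic variety is a smooth variety with a closed nondegenerate algebraic $2$-form. We write $X^{\an}$ for the associated complex manifold. Tensor powers of a line bundle $\cL$ are written $\cL^i$.

\subsubsection*{Quantizations}
A quantization of a symplectic variety or complex symplectic manifold $X$ is a sheaf $\mathcal{A}$ of flat, $\hbar$-adically complete $\CC[[\hbar]]$-algebras, with an isomorphism $\mathcal{A}/\hbar\mathcal{A}\cong\cO_X$ under which $\frac1\hbar[-,-]$ induces the Poisson bracket. In the holomorphic case we require, as usual \cite{NT,KS}, that $\mathcal{A}$ be glued by differential operators from local star products given by bidifferential operators. In the algebraic case this is automatic \cite{Ye}. A quantization of $X$ therefore induces one of $X^{\an}$.

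\subsubsection*{Closed classes}
A class in $H^k(X,\Omega^p_X)$ is called closed if it is killed by the map $d:H^k(X,\Omega^p_X)\to H^k(X,\Omega^{p+1}_X)$.

\subsubsection*{Frame bundles}
If $P\to Y$ is the bundle of frames of a line bundle $\cK$, then $\cO_P=\bigoplus_{i\in\ZZ}\cK^i$. We say that $\cK^i$ has degree $i$, and we grade the cohomology of $\Gm$-equivariant bundles on $P$ accordingly.

\section{Preliminaries}

\subsection{Formal symplectomorphisms}

Let $V$ be a symplectic vector space of dimension $2n$. The completed symmetric algebra $\hat S(V)$ is a Poisson algebra. Its automorphism group is $\Sp(V)\ltimes N$, where $N$ is the pro-unipotent group with Lie algebra
\[ \fn=\prod_{j\geqslant1}\fn_j,\qquad \fn_j=S^{j+2}V . \]
The index $j$ is called the \emph{weight}. Let $N_m$ be the quotient of $N$ by the subgroup corresponding to the weights $j\geqslant m$. The part $H^k(\fn)_w$ of weight $w$ of the continuous cohomology of $\fn$ vanishes for $k>w$. For $m>w$, it coincides with the part of weight $w$ of the algebraic group cohomology $H^k(N_m,\CC)$; see \cite{Ho}.

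A \emph{conformally symplectic bundle} on a variety $Y$ is a vector bundle $\cN$ of rank $2n$ with a nondegenerate pairing $\Lambda^2\cN\to\cK$ into a line bundle, called the multiplier. It determines group schemes $N(\cN)$ and $N_m(\cN)$ over $Y$, whose Lie algebras have the graded pieces
\[ \fn_j(\cN)=S^{j+2}\cN\otimes\cK^{-1}. \]
The group $N(\cN)$ acts on $\hat S(\cN)$ and preserves its $\cK^{-1}$-valued symplectic form.

If $\cM$ is a line bundle, then $\cN\otimes\cM$ is conformally symplectic with multiplier $\cK\otimes\cM^2$, and
\[ \fn_j(\cN\otimes\cM)=\fn_j(\cN)\otimes\cM^j . \]
A section $\tau$ of $\cM$ thus defines a homomorphism
\[ \tau_*:N_m(\cN)\to N_m(\cN\otimes\cM), \]
given in weight $j$ by multiplication by $\tau^j$. We call it \emph{rescaling} by $\tau$. The section $\tau$ is allowed to have zeros.

\subsection{Symplectic families and their characteristic classes}

A \emph{symplectic family} over a smooth variety $P$ is a smooth morphism $\cV\to P$ with a section and a relative symplectic form $\sigma$. We identify $P$ with the image of the section and denote its conormal bundle by $\cE$. Consider the Poisson isomorphisms from $\hat S(\cE)$ to the completion of $\cO_\cV$ along $P$ which induce the identity on $\cE$. They form an $N(\cE)$-torsor on $P$, the \emph{Darboux torsor}.

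For a finite-dimensional representation $F$ of $\Sp(V)$, let $F(\cE)$ be the associated bundle. Substituting the transition functions of the Darboux torsor into polynomial group cocycles gives the \emph{characteristic map}
\begin{equation}\label{eq:chi}
\chi:\big(H^k(\fn)_w\otimes F\big)^{\Sp(V)}\to H^k\big(P,F(\cE)\big).
\end{equation}
It is compatible with cup products, and it only depends on the induced $N_m(\cE)$-torsor if $m>w$. Rescaling that torsor by a function $t$ multiplies $\chi$ by $t^w$.

We call the family \emph{Hamiltonian} if $P$ has an open cover $(P_\alpha)$ with the following data. Over $P_\alpha$ there is a relative $1$-form $\lambda_\alpha$ on $\cV$, vanishing at the points of $P$, such that $d\lambda_\alpha=\sigma$. Over the intersections there is a cocycle of functions $f_{\alpha\beta}$, vanishing to second order along $P$, such that $\lambda_\alpha-\lambda_\beta=df_{\alpha\beta}$ as relative forms.

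\subsection{Rozansky--Witten classes}\label{sec:RW}

The space $H^k(\fn)_k$ is the part of degree $k$ of the quotient of $\Lambda^\bullet(S^3V)^\vee$ by the ideal generated by the image of the transposed bracket
\[ (S^4V)^\vee\to\Lambda^2(S^3V)^\vee. \]
Let $\mathcal{B}_{k,\ell}$ be the space of Jacobi diagrams with $k$ trivalent and $\ell$ univalent vertices, modulo the AS and IHX relations. Contraction of tensors along the edges defines a map
\begin{equation}\label{eq:graphs}
\mathcal{B}_{k,\ell}\to\big(H^k(\fn)_k\otimes\Lambda^\ell V\big)^{\Sp(V)} .
\end{equation}
For $n$ large, this map is bijective by Weyl's fundamental theorems for $\Sp(V)$; the ideal above corresponds to the IHX relation. See \cite{Ko99,Ka}, and \cite{RoW} for the orientations of diagrams.

For a symplectic family, the Darboux torsor modulo weight $2$ is a class $a\in H^1(P,S^3\cE)$. The characteristic class of a diagram is obtained by placing $a$ at each trivalent vertex and contracting.

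A symplectic variety $X$ defines the family $X\times X\to X$, pointed by the diagonal. In this case $\cE=\Omega^1_X$, and the class $a=a_X$ is the Atiyah class up to a nonzero constant \cite{Ka}. The composite of \eqref{eq:graphs} and \eqref{eq:chi} is the Rozansky--Witten map $\RW_X$. We denote by $\theta\in\mathcal{B}_{2,0}$ the theta graph and set
\[ \Theta=\RW_X(\theta)\in H^2(X,\cO_X). \]
For $n=1$, the image of $\theta$ under \eqref{eq:graphs} is already nonzero. Indeed, $\Lambda^2S^3V=S^4V\oplus\CC$, and $\theta$ is the invariant skew form on $S^3V$.

\subsection{The first obstruction to quantization}

The class $\Theta$ appears as an obstruction in \cite{NT,BK}. We need a version of this fact which allows for arbitrary corrections of first order. For $c,c'\in H^1(X,\Omega^1_X)$, let $\langle c,c'\rangle\in H^2(X,\cO_X)$ be their cup product followed by contraction with the Poisson tensor.

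\begin{proposition}\label{prop:obstruction}
If a complex symplectic manifold $X$ admits a quantization, there is a closed class $c\in H^1(X,\Omega^1_X)$ such that $\Theta+\langle c,c\rangle$ is closed.
\end{proposition}

\begin{proof}
The jets of sections of a quantization form a bundle of formal Weyl algebras with a flat connection \cite{NT,BK}. The automorphism group of the formal Weyl algebra is an extension of a symplectic group by a pro-unipotent group. We may therefore identify this bundle smoothly with $\hat S(\Omega^1_X)[[\hbar]]$, endowed with the fiberwise Moyal product, by an isomorphism inducing the identity on $\Omega^1_X$.

Choose a smooth symplectic connection $\nabla$ on $\Omega^1_X$ with $\nabla^{0,1}=\bar\partial$. The flat connection takes the form
\[ \nabla+\tfrac1\hbar[\gamma,-],\qquad \gamma=\gamma_0+\hbar\gamma_1+\hbar^2\gamma_2+\cdots, \]
where each $\gamma_i$ is a $1$-form with values in $\hat S^{\geqslant1}(\Omega^1_X)$. Modulo $\hbar$, this is the Fedosov resolution of $\cO_X$. In particular, the linear part of $\gamma_0$ is the tautological form of type $(1,0)$. The $(0,1)$-part of $\gamma_0$ begins with a cubic term $a$, which represents $a_X$ up to sign. Let $c$ be the linear part of $\gamma_1^{0,1}$, a $(0,1)$-form with values in $\Omega^1_X$.

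By flatness and the Bianchi identity,
\[ \Xi=R^\nabla+\nabla\gamma+\tfrac1{2\hbar}[\gamma,\gamma]=\Xi_0+\hbar\,\Xi_1+\hbar^2\,\Xi_2+\cdots \]
is a series of closed scalar $2$-forms. We compute it by taking constant terms in the fiber variables. The Moyal commutator is
\[ \tfrac1\hbar[u,v]=\{u,v\}+\tfrac{\hbar^2}{24}\Pi^3(u,v)+O(\hbar^4), \]
where $\Pi^3$ denotes triple contraction with the Poisson tensor. Since $\gamma_0^{0,1}$ has no linear term, we obtain
\[ \Xi_1^{0,2}=0,\qquad \Xi_1^{1,1}=\pm c,\qquad \Xi_2^{0,2}=\tfrac12\langle c,c\rangle+\tfrac1{48}\Pi^3(a,a). \]
The equation $d\,\Xi_1=0$ shows that $\bar\partial c=0$ and that $\partial c$ is $\bar\partial$-exact. The equation $d\,\Xi_2=0$ shows that $\partial\,\Xi_2^{0,2}$ is $\bar\partial$-exact. As $\Pi^3(a,a)$ represents a nonzero multiple of $\Theta$, it remains to multiply $c$ by a suitable constant.
\end{proof}

\section{Realization by algebraic families}

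This section contains the proof of the following theorem.

\begin{theorem}\label{thm:real}
For all $n\geqslant1$ and $m\geqslant2$, there is a Hamiltonian family $\cV\to P$ of relative dimension $2n$, with $\cV$ and $P$ quasi-projective, whose characteristic map \eqref{eq:chi} is injective for all $F$, all $k$ and all $w<m$.
\end{theorem}

\subsection{A universal torsor of finite order}

Write $V=(\CC^2)^{\oplus n}$, let $\SL_2$ act diagonally, and set $G=\SL_2\ltimes N_m$. Given a $G$-torsor, we write $\underline F$ for the bundle associated with a $G$-module $F$. The torsor amounts to an $\SL_2$-torsor together with an $N_m(\underline V)$-torsor.

\begin{lemma}\label{lem:B}
There exist a smooth projective unirational variety $B$ of dimension at least $4$, a conformally symplectic bundle $\cN$ on $B$ with multiplier $\cK$, an $N_m(\cN)$-torsor $\cT$, and a dense open subset $U\subset B$, with the following properties.
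\begin{enumerate}
\item Over $U$, the pair $(\cN,\cT)$ comes from a $G$-torsor. In particular, $\cN|_U=\underline V$ and $\cK|_U=\cO_U$.
\item The map $H^k(G,F)\to H^k(U,\underline F)$ is bijective for $k\leqslant m$ and all finite-dimensional $G$-modules $F$.
\item $\Pic U\cong\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction of $U$ is that of \cite{To}. Let $E$ be a faithful $G$-module with a trivial summand, so that $G\times\Gm$ is a closed subgroup of $\GL(E)$. Let $W^\circ$ be the set of surjective maps in $W=\Hom(\CC^r,E)$, and put
\[ U=W^\circ/(G\times\Gm). \]
This is a homogeneous space under $\GL_r$, hence a smooth quasi-projective unirational variety. It carries the $G$-torsor $W^\circ/\Gm$.

For $r$ large, the complement of $W^\circ/\Gm$ in the projective space $\mathbb{P}(W)$ has codimension greater than $m+1$. Removing it does not change the cohomology of $\cO$ in degrees at most $m$. As $R\Gamma(\mathbb{P}(W),\cO)=\CC$, this gives (2). The variety $W^\circ$ has trivial Picard group and only constant units. Hence $\Pic U$ is the character group of $G\times\Gm$, which is $\ZZ$.

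By resolution of singularities, $U$ has a smooth projective compactification $B$ such that $B\setminus U$ is a divisor $\partial B$ and $\underline{\CC^2}$ extends to a vector bundle $\mathcal{R}$ on $B$. The bundle $\mathcal{R}^{\oplus n}$ is conformally symplectic with multiplier $\det\mathcal{R}$.

Take a finite affine cover of $B$. Its trace on $U$ is affine, so it trivializes our $N_m(\underline V)$-torsor. The transition functions have poles of finite order along $\partial B$. For $e$ large, they are therefore regular sections of $N_m(\cN)$, where $\cN=\mathcal{R}^{\oplus n}\otimes\cO(e\,\partial B)$. They define $\cT$.
\end{proof}

\subsection{Removing the obstructions of high weight}

\begin{lemma}\label{lem:M}
There is a very ample line bundle $\cM$ on $B$ such that $\cN\otimes\cM$ is ample and the following hold.
\begin{enumerate}
\item $H^2(B,\fn_j(\cN)\otimes\cM^k)=0$ whenever $1\leqslant j\leqslant mk$.
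\item $H^1(B,\cF\otimes\cK^i\otimes\cM^k)=0$ for $\cF=\cO_B$ and for $\cF=\cN$, whenever $k\neq0$ and $|i|\leqslant m|k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Griffiths' vanishing theorem \cite[\S7.3]{La}. If $\mathcal{G}$ is a globally generated bundle and $\mathcal{H}$ is an ample line bundle, then
\[ H^p(B,\omega_B\otimes S^j\mathcal{G}\otimes\det\mathcal{G}\otimes\mathcal{H})=0\qquad\text{for $p>0$ and $j\geqslant0$}. \]
Choose a very ample $\cL$ such that $\mathcal{G}=\cN\otimes\cL$, $\cK\otimes\cL$ and $\cK^{-1}\otimes\cL$ are globally generated. Put $\cM=\cL^e$.

Suppose that $k\geqslant1$ and $j+|i|\leqslant4mk$. The bundle $S^j\cN\otimes\cK^i\otimes\cM^k$ is the tensor product of $S^j\mathcal{G}$, a globally generated line bundle, and $\cL^{ek-j-|i|}$. The last exponent is at least $e-4m$. For $e$ large, this bundle therefore has no higher cohomology, and neither does its tensor product with $\omega_B$. This gives (1), and it gives (2) for $k>0$. The case $k<0$ follows by Serre duality, since $\cN^\vee\cong\cN\otimes\cK^{-1}$.
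\end{proof}

Choose a section $s$ of $\cM^m$ with smooth zero divisor, and let $\rho:Y\to B$ be the cyclic cover of degree $m$ which it defines. Then $Y$ is a smooth projective variety, and $\rho^*\cM$ has a section $\tau$ with $\tau^m=s$. For every vector bundle $\cF$ on $B$ and every $j\in\ZZ$,
\begin{equation}\label{eq:cover}
H^p\big(Y,\rho^*(\cF\otimes\cM^j)\big)=\bigoplus_{l=0}^{m-1}H^p(B,\cF\otimes\cM^{j-l})\,\tau^l .
\end{equation}
Set
\[ \cN_Y=\rho^*(\cN\otimes\cM),\qquad \cK_Y=\rho^*(\cK\otimes\cM^2),\qquad \cT_Y=\tau_*\rho^*\cT . \]
The bundle $\cN_Y$ is ample and conformally symplectic with multiplier $\cK_Y$, and $\cT_Y$ is an $N_m(\cN_Y)$-torsor.

\begin{proposition}\label{prop:lift}
The torsor $\cT_Y$ lifts to an $N(\cN_Y)$-torsor.
\end{proposition}

\begin{proof}
The obstruction to lifting a torsor from $N_j(\cN_Y)$ to its central extension $N_{j+1}(\cN_Y)$ lies in
\[ H^2\big(Y,\fn_j(\cN_Y)\big)=\bigoplus_{l=0}^{m-1}H^2\big(B,\fn_j(\cN)\otimes\cM^{j-l}\big). \]
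For $j\geqslant m$, we have $j-l\geqslant j-m+1\geqslant j/m$. All these groups therefore vanish by Lemma~\ref{lem:M}(1).
\end{proof}

Twisting $\hat S(\cN_Y)$ by such a lift gives a formal scheme $\hat\cW\to Y$ with a section, whose conormal bundle is $\cN_Y$. It carries a relative symplectic form $\hat\sigma$ with values in $\cK_Y^{-1}$.

\subsection{Algebraization}

Since $\cN_Y$ is ample, Proposition~\ref{prop:alg} of the Appendix applies. It provides a smooth quasi-projective variety $\cW\supset Y$ and a smooth retraction $\pi:\cW\to Y$, whose completion along $Y$ is $\hat\cW\to Y$. It also provides a morphism from $\cW$ to an affine variety $Z$, which contracts $Y$ to a point $z$ and is an isomorphism elsewhere, and for which $\cW\to Y\times Z$ is finite. We shall shrink $Z$ around $z$ when convenient.

The form $\hat\sigma$ need not be algebraic, but it can be approximated by one that is. Let $I$ be the ideal of $Y$ in $\cW$, and let $(Y_\alpha)$ be a finite affine cover of $Y$. The open sets $\pi^{-1}(Y_\alpha)$ are affine. Put
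\[ \cF^0=I^2\otimes\pi^*\cK_Y^{-1},\qquad \cF^1=I\,\Omega^1_{\cW/Y}\otimes\pi^*\cK_Y^{-1}. \]
The relative differential $d:\cF^0\to\cF^1$ is well defined and injective.

\begin{lemma}\label{lem:forms}
There are sections $\lambda_\alpha$ of $\cF^1$ over $\pi^{-1}(Y_\alpha)$, and a cocycle $(f_{\alpha\beta})$ with values in $\cF^0$, such that $\lambda_\alpha-\lambda_\beta=df_{\alpha\beta}$ and such that $\sigma=d\lambda_\alpha$ is congruent to $\hat\sigma$ modulo $I^{m+1}$.
\end{lemma}

\begin{proof}
By the formal Poincar\'e lemma, there are formal data $(\hat\lambda_\alpha,\hat f_{\alpha\beta})$ of this kind with $d\hat\lambda_\alpha=\hat\sigma$.

For a coherent sheaf $\cF$ on $\cW$, the $\cO(Z)$-module $H^1(\cW,\cF)$ is finitely generated and supported at $z$. The theorem on formal functions then shows that
\[ H^1(\cW,\cF)=H^1(\hat\cW,\hat\cF), \]
and that $H^0(\cW,\cF)$ is dense in $H^0(\hat\cW,\hat\cF)$.

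We apply this first to $\cF^0$. After changing $\hat f$ by a coboundary, and the $\hat\lambda_\alpha$ by the corresponding exact forms, we may assume that $\hat f$ is an algebraic cocycle $f$. The cocycle $df$ is then a coboundary on $\hat\cW$, hence on $\cW$. So $df_{\alpha\beta}=\lambda_\alpha-\lambda_\beta$ with $\lambda_\alpha$ algebraic. The differences $\hat\lambda_\alpha-\lambda_\alpha$ glue to a global section of $\hat\cF^1$. Approximate it modulo $I^{m+2}$ by an algebraic section, and add the latter to each $\lambda_\alpha$.
\end{proof}

The form $\sigma$ is nondegenerate along $Y$. As $\cW\to Z$ is proper, it is nondegenerate everywhere after shrinking $Z$. By Moser's argument, $\sigma$ and $\hat\sigma$ differ locally on $Y$ by a formal automorphism congruent to the identity modulo $I^{m+2}$. They therefore have the same Darboux torsor modulo weight $m$, namely $\cT_Y$.

\subsection{End of the proof}\label{sec:end}

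Let $P\to Y$ be the bundle of frames of $\cK_Y$, and put $\cV=\cW\times_YP$. Since $\cK_Y$ is trivialized on $P$, Lemma~\ref{lem:forms} makes $\cV\to P$ a Hamiltonian family. Its conormal bundle $\cE$ is the pull-back of $\cN_Y$. Its Darboux torsor modulo weight $m$ is the pull-back of $\cT_Y$.

To compute its characteristic classes, we use the bundle $P^\circ$ of frames of $\rho^*\cM$ over $\rho^{-1}(U)$. As $\cK|_U=\cO_U$, the square of such a frame is a frame of $\cK_Y$. We obtain morphisms
\[ U\xleftarrow{\ \nu\ }P^\circ\xrightarrow{\ \iota\ }P . \]
On $P^\circ$ the bundle $\cM$ is trivialized, so that $\tau$ becomes a function $t$. The morphism $\nu$ is affine, and
\begin{equation}\label{eq:summands}
\nu_*\cO_{P^\circ}=\bigoplus_{i\in\ZZ}\ \bigoplus_{l=0}^{m-1}\cM^i|_U\;t^l .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $\phi$ be a nonzero element of $(H^k(\fn)_w\otimes F)^{\Sp(V)}$ with $w<m$. Then $k<m$, and $\phi$ is a nonzero element of
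\[ \big(H^k(N_m,\CC)\otimes F\big)^{\SL_2}=H^k(G,F). \]
By Lemma~\ref{lem:B}(2), its image $\phi_U\in H^k(U,\underline F)$ is nonzero.

On $P^\circ$, we have $\iota^*\cE=\nu^*\underline V$, and the Darboux torsor modulo weight $m$ is $\nu^*\cT$ rescaled by $t$. Hence
\begin{equation}\label{eq:value}
\iota^*\chi(\phi)=t^w\,\nu^*\phi_U .
\end{equation}
Since $w<m$, the sheaf $\cO_U\,t^w$ is one of the summands in \eqref{eq:summands}. The class \eqref{eq:value} is therefore nonzero.
\end{proof}

\begin{remark}
For $n=1$, the space $H^5(\fn)_{10}^{\Sp(V)}$ contains the leafwise factor of the Gelfand--Kalinin--Fuks class \cite{KM}. Theorem~\ref{thm:real} shows that this factor is nonzero on a family of symplectic surfaces.
\end{remark}

\section{Universality of Rozansky--Witten classes}

\begin{theorem}\label{thm:RW}
For all $k,\ell\geqslant0$, there is a quasi-projective symplectic variety $X$ such that $\RW_X:\mathcal{B}_{k,\ell}\to H^k(X,\Omega^\ell_X)$ is injective.
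\end{theorem}

We deduce this from Theorem~\ref{thm:real} by embedding a Hamiltonian family in a symplectic variety. The construction is a form of minimal coupling \cite{We}.

\subsection{The symplectic variety of a Hamiltonian family}\label{sec:X}

Let $\cV\to P$ be a Hamiltonian family. Let $X_\alpha$ be the set of covectors on $\cV|_{P_\alpha}$ whose restriction to the fiber of $\cV\to P$ is $\lambda_\alpha$. Translation by the total differential of $-f_{\alpha\beta}$ identifies $X_\alpha$ with $X_\beta$ over $P_\alpha\cap P_\beta$, and it preserves the canonical $2$-form of the cotangent bundle.

The $X_\alpha$ thus glue to an affine bundle $X\to\cV$ with a closed $2$-form. The variety $X$ is smooth, and it is quasi-projective if $\cV$ is. The zero covectors at the points of $P$ define an embedding $P\subset X$.

\begin{lemma}\label{lem:X}
The variety $X$ is symplectic, and there is a decomposition
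\[ \Omega^1_X|_P=\cE\oplus\Omega^1_P\oplus T_P \]
with the following properties.
\begin{enumerate}
\item The projection onto $\Omega^1_P$ is the restriction of forms. The Poisson tensor is the orthogonal sum of the pairing on $\cE$ and the duality between $\Omega^1_P$ and $T_P$.
\item The class $a_X|_P$ is represented by a cocycle with values in
\[ S^3\cE\ \oplus\ (\Omega^1_P\otimes S^2\cE)\ \oplus\ (S^2\Omega^1_P\otimes T_P), \]
whose first component represents the class $a$ of the family.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be local \'etale coordinates on $P$. The tautological $1$-form on $X_\alpha$ is locally a lift of $\lambda_\alpha$ plus $\sum p_i\,dq_i$, where the $p_i$ are affine coordinates on the fibers of $X\to\cV$. The top power of its differential is a nonzero multiple of $\sigma^n\wedge\prod_i dp_i\wedge dq_i$. So $X$ is symplectic.

Now choose fiberwise formal Darboux coordinates $v$ on $\cV$, centered on $P$. As a relative form, $\lambda_\alpha=\lambda_0(v)+dg$, where $\lambda_0$ is the homogeneous primitive of the standard symplectic form and $g$ lies in the ideal $(v)^2$. Define the $p_i$ by writing the tautological form as
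\[ \lambda_0(v)+dg+\sum p_i\,dq_i , \]
where $dg$ is now the total differential. Then $(v,q,p)$ are formal Darboux coordinates on $X$ along $P$. Since $f_{\alpha\beta}\in(v)^2$, two such systems are related by
\[ q'=q'(q),\qquad v'=v'(q,v),\qquad p'=A(q)\,p+b(q,v), \]
with $v'(q,0)=0$ and $b\in(v)^2$. Along $P$, the differential of this change of coordinates is block diagonal. This gives the decomposition, with summands spanned by $dv$, $dq$ and $dp$, and it gives (1).

Center both systems at a point of $P$ and identify their linear parts. The quadratic part of the change of coordinates is then the Hamiltonian vector field of a cubic polynomial, and these cubics form a cocycle representing $a_X|_P$. The shape of $q'$ shows that every monomial containing a variable $p$ is of type $pqq$. The condition $v'(q,0)=0$ excludes the type $qqv$, and the shape of $p'$ excludes the type $qqq$. The remaining types are $qvv$ and $vvv$. The terms of type $vvv$ describe the change of the coordinates $v$ on one fiber of $\cV$. This proves (2).
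\end{proof}

\subsection{Comparison of characteristic classes}

\begin{proposition}\label{prop:restrict}
For $D\in\mathcal{B}_{k,\ell}$, the image of $\RW_X(D)$ under the restriction and projection
\[ H^k(X,\Omega^\ell_X)\to H^k(P,\Lambda^\ell\cE) \]
is the characteristic class $\chi(D)$ of the family $\cV\to P$.
\end{proposition}

\begin{proof}
Let $D$ be a single diagram, and expand the contraction using Lemma~\ref{lem:X}. A term is given by a labeling of the half-edges at the trivalent vertices by $v$, $q$ or $p$, in which each vertex has type $vvv$, $qvv$ or $pqq$.

The half-edges leading to univalent vertices are labeled $v$, because we project onto $\Lambda^\ell\cE$. Each inner edge joins $v$ to $v$, or $p$ to $q$. There are thus as many labels $p$ as labels $q$. If $x$ vertices have type $pqq$ and $y$ vertices have type $qvv$, then $x=2x+y$, so $x=y=0$. The only remaining term is $\chi(D)$.
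\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RW}]
Take $n$ so large that \eqref{eq:graphs} is injective, and take $m>\max(k,1)$. Let $X$ be the symplectic variety of the family given by Theorem~\ref{thm:real}, and apply Proposition~\ref{prop:restrict}.
\end{proof}

\section{Application: failure of Fedosov's existence theorem}

\begin{theorem}\label{thm:noquant}
There is a quasi-projective symplectic variety $X$ such that neither $X$ nor $X^{\an}$ admits a quantization.
\end{theorem}

Let $\cV\to P$ be the family constructed in the proof of Theorem~\ref{thm:real} for $n=1$ and $m=3$. Let $X$ be its symplectic variety, as in Section~\ref{sec:X}. We keep the notation of Section~\ref{sec:end}.

By Proposition~\ref{prop:restrict}, we have $\Theta|_P=\chi(\theta)$. This class is obtained by contracting two copies of a class in $H^1(Y,S^3\cN_Y\otimes\cK_Y^{-1})$ along three edges. It therefore lies in $H^2(Y,\cK_Y)$, the part of degree one of $H^2(P,\cO_P)$. As $\theta$ is nonzero of weight $2<m$, Equation~\eqref{eq:value} gives
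\begin{equation}\label{eq:theta}
\iota^*(\Theta|_P)\neq0 .
\end{equation}
Being of nonzero degree, the class $\Theta|_P$ is not closed. The next lemma shows that corrections of first order cannot change this.

\begin{lemma}\label{lem:rigid}
The map $\iota^*$ vanishes on $H^1(P,\cO_P)$, on $H^1(P,\cE)$, and on the closed classes in $H^1(P,\Omega^1_P)$.
\end{lemma}

\begin{proof}
The $\SL_2$-module $H^1(N_3,\CC)$ is contained in $(S^3V\oplus S^4V)^\vee$, so it contains neither $\CC$ nor $V$. Hence $H^1(G,\CC)=H^1(G,V)=0$. By Lemma~\ref{lem:B}(2),
\begin{equation}\label{eq:H1U}
H^1(U,\cO_U)=H^1(U,\underline V)=0 .
\end{equation}

The parts of degree $i$ of $H^1(P,\cO_P)$ and $H^1(P,\cE)$ are the groups
\[ H^1\big(Y,\rho^*(\cF\otimes\cK^i\otimes\cM^j)\big), \]
with $(\cF,j)=(\cO_B,2i)$ and $(\cF,j)=(\cN,2i+1)$ respectively. Decompose them by \eqref{eq:cover}. If $k=j-l$ is nonzero, with $0\leqslant l\leqslant2$, then $|i|\leqslant3|k|$, and the corresponding summand vanishes by Lemma~\ref{lem:M}(2). The only possible summand is thus $H^1(B,\cF\otimes\cK^i)\,\tau^j$. It restricts to zero over $U$ by \eqref{eq:H1U}. This proves the first two assertions.

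Let $b\in H^1(P,\Omega^1_P)$ be closed. Its homogeneous components are closed too, so we may assume that $b$ has degree $i$. Let $\xi$ be the Euler vector field of $P$, acting as multiplication by the degree. If $i\neq0$, Cartan's formula gives
\[ b=\tfrac1i\,d(\xi\lrcorner\, b),\qquad \xi\lrcorner\, b\in H^1(P,\cO_P). \]
Then $\iota^*b=0$ by the first assertion.

Suppose that $i=0$. The ramification divisor of $\rho$ is a smooth ample divisor of $Y$, and it maps isomorphically onto a smooth ample divisor of $B$. As $\dim B\geqslant4$, the Lefschetz hyperplane theorem shows that $\rho^*:H^p(B,\CC)\to H^p(Y,\CC)$ is bijective for $p\leqslant2$. Since $B$ is unirational, $H^1(B,\cO_B)=H^2(B,\cO_B)=0$. It follows that $H^1(Y,\cO_Y)=0$, and that $H^1(Y,\Omega^1_Y)$ is spanned by first Chern classes of line bundles on $B$.

The $1$-forms of degree zero on $P$ form an extension of $\cO_Y$ by $\Omega^1_Y$. So $b$ comes from $H^1(Y,\Omega^1_Y)$, and is a linear combination of such Chern classes. Now $\Pic U\cong\ZZ$, and $\cM|_U$ is nontrivial because $\cM$ is very ample and $H^0(U,\cO_U)=\CC$. Every Chern class of a line bundle on $U$ is therefore a multiple of $c_1(\cM)$. As $\cM$ is trivial on $P^\circ$, we conclude that $\iota^*b=0$.
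\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noquant}]
It suffices to treat $X^{\an}$. Suppose that it admits a quantization, and let $c\in H^1(X^{\an},\Omega^1)$ be the closed class given by Proposition~\ref{prop:obstruction}. Then
\[ u=\big(\Theta+\langle c,c\rangle\big)\big|_P\in H^2(P^{\an},\cO) \]
is closed.

We compute cohomology on $P^{\an}$ with the preimage of a finite Stein cover of $Y^{\an}$, and we expand cochains in Laurent series along the fibers of $P\to Y$. The three summands of $\Omega^1_X|_P$ in Lemma~\ref{lem:X} are $\Gm$-equivariant, and the pairings between them are homogeneous. Each Laurent coefficient of a cocycle is a cocycle with values in a vector bundle on the projective variety $Y$. By GAGA, it defines a homogeneous algebraic class on $P$.

Contracting $du=0$ with the Euler field shows that the coefficient $u_1\in H^2(Y,\cK_Y)$ of degree one vanishes.

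On the other hand, let $c_i\in H^1(P,\Omega^1_X|_P)$ be the Laurent coefficients of $c|_P$. Since $c$ is closed, the $\Omega^1_P$-component of each $c_i$ is closed. By Lemma~\ref{lem:rigid}, the $\cE$-component and the $\Omega^1_P$-component of $c_i$ are killed by $\iota^*$. Lemma~\ref{lem:X}(1) then gives
\[ \iota^*\langle c_i,c_j\rangle=0\qquad\text{for all $i,j$}. \]
The coefficient of degree one of $\langle c,c\rangle|_P$ is a convergent series of cocycles, each of which represents a homogeneous component of some $\langle c_i,c_j\rangle$. The space $H^2(Y,\cK_Y)$ is finite-dimensional, so the coboundaries form a closed subspace and the series converges in cohomology. Its sum lies in the linear span of its terms, hence in the kernel of $\iota^*$. Therefore
\[ 0=\iota^*u_1=\iota^*(\Theta|_P), \]
which contradicts \eqref{eq:theta}.
\end{proof}

\appendix

\section{Formal families with negative normal bundle}

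We recall three theorems of Artin. Let $z$ be a closed point of a variety $Z$.
\begin{enumerate}
\item[(A1)] A complete Noetherian local $\CC$-algebra with residue field $\CC$, which is a domain and is regular away from its closed point, is the completed local ring of a variety at a closed point \cite[Theorem~3.8]{Ar69}.
\item[(A2)] A proper morphism to $\Spec\hat\cO_{Z,z}$ which is an isomorphism away from the closed point is the base change of a proper morphism from an algebraic space to $Z$ which is an isomorphism away from $z$ \cite[Theorem~3.2]{Ar70}.
\item[(A3)] Given a functor on $\cO_Z$-algebras which is locally of finite presentation, each of its points over $\hat\cO_{Z,z}$ is congruent, modulo any prescribed power of the maximal ideal, to a point over an \'etale neighborhood of $z$ \cite[Theorem~1.12]{Ar69}.
\end{enumerate}
The following consequence is in the spirit of \cite[\S6]{Ar70}. We include a proof because we need to keep track of the retraction.

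\begin{proposition}\label{prop:alg}
Let $\cN$ be a nonzero ample vector bundle on a smooth projective variety $Y$. Let $\hat\pi:\hat\cW\to Y$ be a formal scheme with a section whose conormal bundle is $\cN$, and whose structure sheaf is locally isomorphic to $\hat S(\cN)$ as an augmented $\cO_Y$-algebra. Then there exist
\begin{enumerate}
\item a smooth quasi-projective variety $\cW\supset Y$ with a smooth retraction $\pi:\cW\to Y$, whose completion along $Y$ is isomorphic to $\hat\pi$ by an isomorphism inducing the identity on $Y$ and on $\cN$;
\item a morphism from $\cW$ to an affine variety $Z$, which contracts $Y$ to a point $z$ and is an isomorphism elsewhere, such that $\cW\to Y\times Z$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I$ be the ideal of $Y$ and put $R=H^0(\hat\cW,\cO)$. By ampleness, there is $j_0\geqslant2$ such that, for $j\geqslant j_0$, the bundle $S^j\cN$ is globally generated and
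\begin{equation}\label{eq:serre}
H^1(Y,S^j\cN)=H^1(Y,\cN^\vee\otimes S^j\cN)=0 .
\end{equation}
By successive lifting, $H^0(\hat\cW,I^j)\to H^0(Y,S^j\cN)$ is onto for $j\geqslant j_0$. The associated graded algebra of $R$ thus has finite codimension in the finitely generated algebra $\bigoplus_jH^0(Y,S^j\cN)$. It follows that $R$ is a complete Noetherian local ring, and that its maximal ideal generates an ideal of definition of $\hat\cW$.

The formal scheme $\hat\cW$ is therefore proper over $R$, and it carries the pull-back of an ample line bundle on $Y$. By Grothendieck's existence theorem \cite[5.4.5 and 5.4.1]{EGA}, it is the completion of a projective $R$-scheme $\cW_R$, and $\hat\pi$ extends to a morphism $\cW_R\to Y$. The scheme $\cW_R$ is regular and connected, and $H^0(\cW_R,\cO)=R$.

On the blow-up of $\cW_R$ along $Y$, the line bundle $\cO(1)$ is ample on the exceptional divisor, because $\cN$ is ample. This divisor is the reduced special fiber, so $\cO(1)$ is ample relative to $R$ \cite[4.7.1]{EGA}. Away from the special fiber, $\cO(1)$ is trivial. Hence $\cW_R\to\Spec R$ is finite away from the closed point, and it is an isomorphism there since $H^0(\cW_R,\cO)=R$.

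By (A1), we have $R=\hat\cO_{Z,z}$ for an affine variety $Z$. By (A2), the scheme $\cW_R$ is the base change of a proper algebraic space $\cW$ over $Z$, which is isomorphic to $Z$ away from $z$.

Apply (A3) to the functor $C\mapsto\Hom(\cW\times_Z\Spec C,Y)$. After replacing $Z$ by an \'etale neighborhood of $z$, we obtain a morphism $\pi:\cW\to Y$ congruent to $\hat\pi$ modulo $I^{j_0}$. It restricts to the identity of $Y$, and it is smooth along $Y$. The proper morphism $\cW\to Y\times Z$ has finite fibers. It is therefore finite, so $\cW$ is a quasi-projective variety. By properness over $Z$, we may shrink $Z$ so that $\pi$ is smooth everywhere.

It remains to find an automorphism $\varphi$ of $\hat\cW$, congruent to the identity modulo $I^{j_0}$, such that $\hat\pi\circ\varphi=\pi$. Since $\hat\pi$ is formally smooth, the obstruction to extending such a $\varphi$ from $\cO/I^j$ to $\cO/I^{j+1}$ lies in $H^1(Y,\cN^\vee\otimes S^j\cN)$. This group vanishes for $j\geqslant j_0$ by \eqref{eq:serre}.
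\end{proof}

\end{document}
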